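\documentclass[12pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\one}{\mathbf 1}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
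\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Assumption}[Theorem]{Assumption}

\begin{document}

\title{On H\"ormander's Theorem and the Strong Feller Property for Weakly
Coupled L\'evy Type Operators:\\ Necessary and Sufficient Conditions on the Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask for which L\'evy noises H\"ormander's theorem is true. For arbitrary
additive noise, and for multiplicative noise with independent components and
exponential moments, we prove that all uniformly H\"ormander systems have
$C_b^\infty$ transition densities if and only if the noise itself has them.
Neither an order condition nor any regularity of the L\'evy measure is needed.
For additive noise and a real analytic drift, we characterize the strong Feller
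property completely: it holds if and only if the noise is absolutely continuous
modulo the derived Lie algebra of the system. Both results allow
state-dependent regime switching, and the first also allows state-dependent
jump intensities.

\bigskip
\noindent{\bf Mathematics Subject Classification.} 60J35, 60J76, 60G51, 60H10, 35H10.
\end{abstract}

\section{Introduction}

We study the smoothing properties of the following weakly coupled operator. Let
$\bS:=\{1,\dots,n_0\}$. For $f:\R^d\times\bS\to\R$ put
\begin{equation}\label{A}
\A f(x,k):=\LL_kf(x,k)+\sum_{l\ne k}q_{kl}(x)\bigl(f(x,l)-f(x,k)\bigr),
\end{equation}
where $q_{kl}\ge0$ and each $\LL_k$ is a L\'evy type operator of the form
\begin{equation}\label{L}
\begin{aligned}
\LL f(x):={}&V_0f(x)+\frac12\sum_{i,j=1}^m\Gamma_{ij}V_iV_jf(x)\\
&+\int_{\R^m}\bigl(f(e^{z\cdot V}x)-f(x)-\one_{\{|z|\le1\}}\,z\cdot Vf(x)\bigr)
\kappa(x,z)\,\nu(\d z).
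\end{aligned}
\end{equation}
Here $V_0,\dots,V_m$ are vector fields on $\R^d$, and $e^{z\cdot V}$ is the time
one flow of $z\cdot V:=\sum_{i=1}^mz_iV_i$. The matrix $\Gamma$ and the measure
$\nu$ are the Gaussian covariance and the L\'evy measure of a L\'evy process $Z$
in $\R^m$, the \emph{noise}. Its exponent $\psi$ satisfies
\[
\re\psi(\xi)=\tfrac12\lan\Gamma\xi,\xi\ran+\int(1-\cos\lan\xi,z\ran)\,\nu(\d z).
\]
All data in \eqref{L} may depend on $k$, and we usually suppress this index. If
$\kappa\equiv1$, then $\LL$ generates the Marcus equation
\begin{equation}\label{SDE}
\d X=V_0(X)\,\d t+\sum_{i=1}^mV_i(X)\diamond\d Z^i,
\end{equation}
which is the jump analogue of a Stratonovich equation. The noise is
\emph{additive} if $V_1,\dots,V_m$ are constant.

\begin{Definition}
A c\`adl\`ag process $(X,\Lambda)$ in $\R^d\times\bS$ is a \emph{martingale
solution} for $\A$ if $f(X_t,\Lambda_t)-\int_0^t\A f(X_s,\Lambda_s)\,\d s$ is a
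martingale for every $f\in C_c^\infty(\R^d\times\bS)$. The martingale problem is
\emph{well-posed} if a solution exists and is unique in law for every initial
distribution. The resulting semigroup $(P_t)$ is \emph{strong Feller} if $P_tf$
is continuous for all $t>0$ and all bounded Borel $f$.
\end{Definition}

\cite{XZ} prove the strong Feller property for weakly coupled L\'evy type
operators whose diffusion matrices are uniformly elliptic. Related results are
in \cite{Shao}, \cite{XYZ} and \cite{KZ}. In that line of work the smoothing
comes from an elliptic diffusion or is assumed regime by regime. One would like
to know exactly when it takes place if the equation is degenerate and the noise
may consist of jumps alone.

For Brownian noise the answer is the bracket condition of \cite{Ho}. Its
extension to jumps has been pursued since \cite{Bi83} and \cite{Le}, mainly by
Malliavin calculus; see \cite{Pi}, \cite{KT}, \cite{Ca}, \cite{Kun},
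\cite{SZ}, \cite{Zh} and \cite{HPZ}. To our knowledge, the smoothness theorems
for nonlinear equations that allow iterated brackets all impose an \emph{order
condition}. This is a power lower bound such as
\begin{equation}\label{order}
\int_{|z|\le r}\lan e,z\ran^2\,\nu(\d z)\ge c\,r^{2-\alpha},
\qquad |e|=1,\quad 0<r\le1,
\end{equation}
for some $\alpha>0$. Many of them also require $\nu$ to have a smooth density.
Far less is needed for $Z$ itself. It has $C_b^\infty$ densities exactly when
\begin{equation}\label{HW}
\lim_{|\xi|\to\infty}\frac{\re\psi(\xi)}{\log|\xi|}=\infty
\end{equation}
\citep{HW,KS}, and it is strong Feller exactly when it has densities \citep{Ha}.
Noises of such generality have been treated in dimension one by \cite{NS}, for
nondegenerate drifts by \cite{Kul}, and for linear drifts by \cite{PZ},
\cite{BK} and \cite{Si}.

Our first main result, Theorem \ref{thm-smooth} with Corollary \ref{cor-iff},
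shows that the necessary condition \eqref{HW} is also sufficient for
H\"ormander's theorem. This holds for every additive noise, and for multiplicative
noise with independent components and exponential moments. For dependent
components acting through noncommuting fields, we prove sufficiency of a
logarithmic condition of the type introduced by \cite{Ka}.

The proof does not use Malliavin calculus. We compare $\partial_t-\LL$ with the
second order operator $\partial_t-V_0-\sum V_i^2$. By the maximal estimate of
\cite{RS}, the jump part of $\LL$ is a negligible perturbation of this operator
at high frequencies, whatever $\nu$ is. It follows that a solution oscillating at
frequency $\la$ must oscillate at frequency $\la^\e$ along some noise field.
There \eqref{HW} damps it at a rate much larger than $\log\la$. The use of
superlogarithmic estimates to prove hypoellipticity goes back to \cite{Mo}.

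Our second main result, Theorem \ref{thm-exact}, is a necessary and sufficient
condition for the strong Feller property when the noise is additive and the drift
is real analytic. It makes no assumption on $Z$. In particular, under
H\"ormander's condition the solution is strong Feller as soon as the noise is, and
it is often strong Feller when the noise is not. Here we vary the jump times, as
in \cite{NS} and \cite{Kul}, and determine exactly which directions this
regularizes.

Section \ref{sect-prelim} contains the assumptions and the estimate that we
quote. Section \ref{sect-mp} constructs the process. Smooth densities are
obtained in Section \ref{sect-smooth}, and Section \ref{sect-SF} treats the strong
Feller property.

We write $\|\cdot\|$ and $\lan\cdot,\cdot\ran$ for the $L^2$ norm and inner
product; the latter also denotes the Euclidean product. The Sobolev space $H^s$,
$s\in\R$, has norm $\|f\|_s=\|\lan D\ran^sf\|$, where
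$\lan D\ran=(1-\Delta)^{1/2}$, and $H^\infty:=\bigcap_sH^s$. Functions on
$\R^d\times\bS$ are viewed as vector valued. The Fourier projection in $x$ onto
$\{|\xi|\le\la\}$ is $\Pi_\la$. Functions in $C_b^\infty$ are bounded together
with all their derivatives. Constants $c,C>0$ may change from line to line.

\subsection{Assumptions and Preliminaries}\label{sect-prelim}

Each assumption is imposed in every regime.

\begin{Assumption}\label{ass-reg}\leavevmode
\begin{itemize}
\item[(i)] $V_0,\dots,V_m\in C_b^\infty$.
\item[(ii)] The function $\kappa$ is Borel, smooth in $x$, and lies between two
positive constants. For every $N$, the function
$\varrho_N(z):=\max_{1\le|\alpha|\le N}\sup_x|\partial_x^\alpha\kappa(x,z)|$ is
bounded, and $\int_{|z|\le1}|z|\varrho_N(z)\,\nu(\d z)<\infty$.
\item[(iii)] $q_{kl}\in C_b^\infty$. Moreover, either the noise is additive or
$\int_{|z|>1}e^{p|z|}\nu(\d z)<\infty$ for all $p$.
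\end{itemize}
\end{Assumption}

Put $\mathcal W_0:=\{V_1,\dots,V_m\}$ and
$\mathcal W_{n+1}:=\mathcal W_n\cup\{[V_i,W]:0\le i\le m,\ W\in\mathcal W_n\}$.
\emph{H\"ormander's condition} holds at $x$ if the values at $x$ of the fields in
$\bigcup_n\mathcal W_n$ span $\R^d$. Its uniform version is the following.

\begin{Assumption}\label{ass-hor}
There are $n$ and $c>0$ such that
$\sum_{W\in\mathcal W_n}\lan W(x),\xi\ran^2\ge c|\xi|^2$ for all $x,\xi\in\R^d$.
\end{Assumption}

\begin{Assumption}\label{ass-noise}
The coordinates of $Z$ can be grouped into independent blocks, each of which
satisfies one of the following conditions. In them, $\Gamma$, $\nu$ and $\psi$
refer to the block.
\begin{itemize}
\item[(HW)] The fields $V_i$ of the block commute, and \eqref{HW} holds.
\item[(K)] The matrix $a(r):=\Gamma+\int_{|z|\le r}zz^T\nu(\d z)$ satisfies
$a(r)\ge c\,(\tr a(r))I$ for small $r$, and
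$\tr a(r)/(r^2|\log r|)\to\infty$ as $r\downarrow0$.
\end{itemize}
\end{Assumption}

\begin{Remark}
The commutation in (HW) is automatic for one-dimensional blocks and for additive
noise. The measure $\sum_{n\ge2}n\log n\,\delta_{2^{-n}}$ satisfies \eqref{HW},
and so does $z^{-1}\log|\log z|\,\d z$ on $(0,1/e)$. Neither satisfies
\eqref{order}, and the first is purely atomic. For $\sum_nn\,\delta_{2^{-n}}$,
condition \eqref{HW} fails along $\xi=2^{n+1}\pi$.
\end{Remark}

Let $K_i:=V_i+\frac12\dv V_i$ for $0\le i\le m$, and
$K_z:=\sum_{i=1}^mz_iK_i$. These operators are skew-adjoint on their maximal
domains in $L^2$. The unitary operator $e^{K_z}$ is composition with
$e^{z\cdot V}$, multiplied by the square root of its Jacobian. Write
$\Gamma=\sum_j\gamma_j\gamma_j^T$, with each vector $\gamma_j$ supported in one
block, and set
\begin{equation}\label{E}
\EE(f):=\sum_j\|K_{\gamma_j}f\|^2+\int_{|z|\le1}\|e^{K_z}f-f\|^2\,\nu(\d z).
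\end{equation}
For functions that also depend on $k$ or on $t$, we sum \eqref{E} over $k$ or
integrate it over $t$.

We shall use the following theorem of \cite{RS}; a detailed treatment including
the drift is in \citet[Chapter 11]{BB}. Given vector fields $Y_0,\dots,Y_p$,
assign weight $2$ to $Y_0$ and weight $1$ to the others. Let $\cS^n(O)$ be the
Hilbert space of functions $w$ such that $Y_{i_1}\cdots Y_{i_\ell}w\in L^2(O)$
for all words of total weight at most $n$.

\begin{Theorem}[Rothschild and Stein]\label{thm-RS}
Suppose that the smooth real fields $Y_0,\dots,Y_p$ and their iterated brackets
span the tangent space at every point of an open set $O$. Let
$G=Y_0+\sum_{i\ge1}Y_i^2+h$, with $h$ a smooth function. Fix open sets
$O'\Subset O''\Subset O$, a function $\zeta\in C_c^\infty(O'')$ and an integer
$n\ge0$. Then there are $\delta,C>0$ such that
\begin{equation}\label{RS}
\|w\|_{\cS^{2n+2}(O')}+\|\zeta w\|_{H^\delta}
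\le C\bigl(\|Gw\|_{\cS^{2n}(O'')}+\|w\|_{\cS^{2n}(O'')}\bigr)
\end{equation}
whenever the right-hand side is finite.
\end{Theorem}

Only the case $n=0$ is needed for blocks of type (HW). On $\R^{1+d}$ define the
formally adjoint operators
\[
\G:=1-(\partial_t-K_0)-\sum_{i=1}^mK_i^2,\qquad
\G^*:=1+(\partial_t-K_0)-\sum_{i=1}^mK_i^2 .
\]
Both $-\G$ and $-\G^*$ have the form in Theorem \ref{thm-RS}, with $Y_i=V_i$ and
$Y_0=\pm(\partial_t-V_0)+\sum_{i\ge1}(\dv V_i)V_i$. Either choice of fields gives
the same space $\cS^n:=\cS^n(\R^{1+d})$, and so do the operators
$\partial_t-K_0,K_1,\dots,K_m$.

\begin{Lemma}\label{lem-global}
Under Assumptions \ref{ass-reg}(i) and \ref{ass-hor}, the operators $\G$ and
$\G^*$ are isomorphisms from $\cS^{2n+2}$ onto $\cS^{2n}$ for every $n\ge0$. With
domain $\cS^2$, they are adjoint to each other in $L^2$. Moreover, $\cS^2$ embeds
continuously in $H^\delta(\R^{1+d})$ for some $\delta>0$.
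\end{Lemma}

\begin{proof}
Take $O'=(-1,1)^{1+d}$ and $O''=2O'$, and let the integer translates of $\zeta$
form a partition of unity. We claim that \eqref{RS} holds for all translates of
$G=-\G$ with the same $\delta$ and $C$.

Otherwise, for each $j$ it fails for some translate $G_j$ with $\delta=1/j$ and
$C=2^{j^2}$. Passing to a subsequence preserves this property. By the
Arzel\`a--Ascoli theorem, we may therefore assume that the coefficients $b_j$ of
$G_j$ (its fields and its potential) satisfy
$\|b_j-b\|_{C^j(3O')}\le2^{-j^2}$ for some smooth $b$. Choose
$\rho\in C_c^\infty((1,4))$ equal to $1$ on $[2,3]$. Then
\[
b+\sum_j\rho(4^j\theta)(b_j-b)
\]
is jointly smooth in the original variables and a new real variable $\theta$. Let
$G(\theta)$ be the operator with these coefficients. Assumption \ref{ass-hor}
passes to the limit $b$, so Theorem \ref{thm-RS} applies to
$G(\theta)+\partial_\theta^2$ near $\theta=0$. Apply it to $w\cdot\chi(4^j\theta)$,
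where $0\ne\chi\in C_c^\infty((2,3))$. For large $j$ this gives \eqref{RS} for
$G_j$, with a fixed $\delta$ and the constant $C4^{j(2n+2)}$. This contradiction
proves the claim. The same argument applies to $\G^*$.

Sum the squares of \eqref{RS} over the integer translates, and use induction on
$n$. We obtain the embedding, and we find that $w\in L^2$ and $\G w\in\cS^{2n}$
imply $w\in\cS^{2n+2}$, with
$\|w\|_{\cS^{2n+2}}\le C(\|\G w\|_{\cS^{2n}}+\|w\|)$. The same holds for $\G^*$.
For $w\in\cS^2$,
\begin{equation}\label{accretive}
\re\lan\G w,w\ran=\re\lan\G^*w,w\ran=\|w\|^2+\sum_{i=1}^m\|K_iw\|^2 .
\end{equation}
Thus $\G:\cS^2\to L^2$ is injective with closed range. By the regularity just
proved, its Hilbert adjoint is $\G^*$ with domain $\cS^2$. That operator is
injective, so $\G$ is onto. Exchanging the two operators completes the proof.
\end{proof}

\section{Martingale Solution and Feller Property}\label{sect-mp}

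This section uses only Assumption \ref{ass-reg}. We construct the process by the
energy method, since we shall need the resulting Sobolev bounds.

\begin{Lemma}\label{lem-energy}
For every $s\in\R$ the operator $\A:H^{s+2}\to H^s$ is bounded. For
$f\in H^\infty$,
\begin{equation}\label{energy}
\re\lan\A f,f\ran_s\le C_s\|f\|_s^2,\qquad
\re\lan\A f,f\ran\le-c\,\EE(f)+C_0\|f\|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $Y=z\cdot V$, and write $e^Yf=f\circ e^{z\cdot V}$. Put
$Y_s=\lan D\ran^sY\lan D\ran^{-s}$ and $R=Y_s+Y_s^*$. The operators $R$ and
$Y_s^*R+RY_s=R^2+[R,Y_s]$ are pseudodifferential of order zero, with norms at
most $C|z|$ and $C|z|^2$. Hence $\phi(\theta):=\|e^{\theta Y}g\|_s^2$ satisfies
\[
|\phi'|\le C|z|\phi,\qquad|\phi''|\le C|z|^2\phi .
\]
In particular, $e^Y$ has norm at most $e^{C|z|}$ on $H^s$, and it is an isometry
for additive noise. So the jumps with $|z|>1$ define a bounded operator on $H^s$,
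as does the switching term. The same computation gives
$|\re\lan V_0f,f\ran_s|\le C\|f\|_s^2$.

Put $T_z:=e^Y-1-Y$. Expanding the squares, we get
\begin{align}
2\re\lan Y^2g,g\ran_s&=-2\|Yg\|_s^2+\phi''(0),\label{id1}\\
2\re\lan T_zg,g\ran_s&=-\|e^Yg-g\|_s^2+\phi(1)-\phi(0)-\phi'(0).\label{id2}
\end{align}
Identity \eqref{id1} with $z=\gamma_j$ handles the Gaussian part. Now let
$|z|\le1$. We have
\begin{equation}\label{T}
T_z=Y\int_0^1(e^{\theta Y}-1)\,\d\theta=Y^2\int_0^1(1-\theta)e^{\theta Y}\,\d\theta .
\end{equation}
Thus $\|T_zf\|_{s-1}\le C|z|\|f\|_s$ and $\|T_zf\|_{s-2}\le C|z|^2\|f\|_s$. The
second bound proves the boundedness of $\A$.

Let $\sigma=\sqrt{\kappa(\cdot,z)}$. For a suitable $N=N(s)$, the commutator
$[\sigma,\lan D\ran^{2s}]:H^s\to H^{1-s}$ has norm at most $C\varrho_N(z)$. Also,
\[
T_z(\sigma f)-\sigma T_zf=(e^Y\sigma-\sigma)e^Yf-(Y\sigma)f
\]
has $H^s$ norm at most $C|z|\varrho_N(z)\|f\|_s$. Hence
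$\lan\kappa T_zf,f\ran_s$ differs from $\lan T_z(\sigma f),\sigma f\ran_s$ by at
most $C|z|\varrho_N(z)\|f\|_s^2$. By \eqref{id2},
\[
2\re\lan\kappa T_zf,f\ran_s\le-\|(e^Y-1)(\sigma f)\|_s^2
+C\bigl(|z|^2+|z|\varrho_N(z)\bigr)\|f\|_s^2 .
\]
Integration against $\nu$ proves the first inequality in \eqref{energy}. For the
second, note that $(e^Y-1)(\sigma f)$ differs from $\sigma(e^{K_z}-1)f$ by at most
$C|z|\|f\|$ in $L^2$, that $Y-K_z$ is bounded, and that $\sigma$ is bounded below.
\end{proof}

\begin{Theorem}\label{thm-mp}
Under Assumption \ref{ass-reg}, the martingale problem for $\A$ is well-posed and
$(P_t)$ is a Feller semigroup on $C_0(\R^d\times\bS)$. For $f\in H^\infty$, the
function $u(t)=P_tf$ belongs to $C^1([0,\infty);H^\infty)$ and solves
$\partial_tu=\A u$, and
\begin{equation}\label{Hs}
\|P_tf\|_s\le e^{C_st}\|f\|_s,\qquad s\in\R .
\end{equation}
\end{Theorem}

\begin{proof}
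Let $u_n(t)=e^{t\Pi_n\A\Pi_n}\Pi_nf$. By \eqref{energy}, $u_n$ obeys the bounds
\eqref{Hs}. Hence $\partial_tu_n-\A u_n=(\Pi_n-1)\A u_n\to0$ in every $H^s$,
locally uniformly in $t$. Applying \eqref{energy} to differences shows that $u_n$
converges to a solution $u\in C^1([0,\infty);H^\infty)$ with the same bounds.

Fix $s>2+d/2$ and $\mu>C_s$. Then $g=\int_0^\infty e^{-\mu t}u(t)\,\d t$ belongs
to $H^s$, and $(\mu-\A)g=f$. Since $C_c^\infty$ is dense in $H^s$, the range
$(\mu-\A)C_c^\infty$ is dense in $C_0$. The operator $\A$ satisfies the positive
maximum principle. It is conservative, because $\A[\chi(\cdot/n)]\to0$ boundedly
and pointwise when $\chi\in C_c^\infty(\R^d)$ equals $1$ near $0$. By Theorems
4.2.2, 4.2.7 and 4.4.1 of \cite{EK}, its closure generates a Feller process, which
is the unique martingale solution. Finally, $u$ solves the Cauchy problem for this
closure, so $u(t)=P_tf$.
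\end{proof}

\section{Smoothness of Transition Densities}\label{sect-smooth}

Our version of H\"ormander's theorem reads as follows.

\begin{Theorem}\label{thm-smooth}
Let Assumptions \ref{ass-reg}, \ref{ass-hor} and \ref{ass-noise} hold, and let
$t>0$. Then $P_t:H^s\to H^{s'}$ is bounded for all $s,s'\in\R$. The process
$(X,\Lambda)$ has a transition density $p_t(x,k;y,l)$, which is $C_b^\infty$ in
$(x,y)$.
\end{Theorem}

\begin{Corollary}\label{cor-iff}
For any L\'evy process $Z$ in $\R^m$, the following are equivalent.
\begin{itemize}
\item[(a)] $Z_t$ has a $C_b^\infty$ density for every $t>0$.
\item[(b)] Condition \eqref{HW} holds.
\item[(c)] Every equation \eqref{SDE} with additive noise that satisfies
Assumptions \ref{ass-reg}(i) and \ref{ass-hor} has a $C_b^\infty$ transition
density for every $t>0$.
\end{itemize}
If $Z$ has independent components and all exponential moments, the words ``with
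additive noise'' may be deleted from (c).
\end{Corollary}

The main step is Proposition \ref{prop-key}. It says that a solution with
frequencies above $\la$ loses energy at a rate much larger than $\log\la$. We
prove it by testing the equation against $w=\G^{-1}g$, where $g$ is the high
frequency part of the solution. The only terms that require a hypothesis on the
noise are those containing $K_i^2w$. They are estimated in Lemmas \ref{lem-HW}
and \ref{lem-K}.

\begin{Remark}
Several of the papers cited in the Introduction allow It\^o type jump
coefficients, whereas Theorem \ref{thm-smooth} concerns the Marcus form. The two
agree for additive noise. We do not decide whether (K) can be weakened to
\eqref{HW} for a block whose fields do not commute.
\end{Remark}

Until the end of the proof of Proposition \ref{prop-key} we fix a regime, and
norms are taken in $L^2(\R^{1+d})$. Let $v\in C_c^1(\R;H^\infty(\R^d))$ and
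$\la\ge2$. Let $g\in L^2$ satisfy $\Pi_\la g=0$, and put $w:=\G^{-1}g$. By Lemma
\ref{lem-global}, for $\varphi\in L^2$,
\[
|\lan w,\varphi\ran|=|\lan g,(1-\Pi_\la)(\G^*)^{-1}\varphi\ran|
\le C\la^{-\delta}\|g\|\|\varphi\|.
\]
Together with \eqref{accretive}, this gives, for $1\le i,l\le m$,
\begin{equation}\label{w}
\|w\|\le C\la^{-\delta}\|g\|,\qquad
\|K_iw\|\le C\la^{-\delta/2}\|g\|,\qquad
\|K_iK_lw\|\le C\|g\|.
\end{equation}

\begin{Lemma}\label{lem-HW}
Let $i$ belong to a block of type (HW). For all $\eta,M>0$ there is $\la_0$,
independent of $v$ and $g$, such that for $\la\ge\la_0$,
\begin{equation}\label{block}
|\lan v,K_i^2w\ran|\le
\biggl(\eta\|v\|+\sqrt{\frac{\EE(v)}{M\log\la}}\,\biggr)\|g\|.
\end{equation}
\end{Lemma}

\begin{proof}
For $z$ in the block, $z\mapsto e^{K_z}$ is a unitary representation of a vector
group. Let $\mu_v$ be the spectral measure of $v$ for this representation. Then
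\[
\EE(v)\ge\int\Bigl(\lan\Gamma\xi,\xi\ran
+2\int_{|z|\le1}(1-\cos\lan\xi,z\ran)\,\nu(\d z)\Bigr)\mu_v(\d\xi).
\]
The integrand is nonnegative and differs from $2\re\psi$ by a bounded function.
Let $\Theta$ be the spectral projection onto $\{|\xi|>\la^{\delta/4}\}$. By
\eqref{HW}, $\|\Theta v\|^2\le\EE(v)/\omega(\la)$ for large $\la$, where
$\omega(\la)/\log\la\to\infty$. Now \eqref{w} gives
\begin{align*}
|\lan v,K_i^2w\ran|&\le\|K_i^2(1-\Theta)v\|\|w\|+\|\Theta v\|\|K_i^2w\|\\
&\le C\Bigl(\la^{-\delta/2}\|v\|+\sqrt{\EE(v)/\omega(\la)}\Bigr)\|g\|.\qedhere
\end{align*}
\end{proof}

\begin{Lemma}\label{lem-K}
The conclusion of Lemma \ref{lem-HW} also holds for blocks of type (K).
\end{Lemma}

\begin{proof}
We split $w$ into dyadic pieces and approximate $K_i$ on each piece by jumps of
the matching size.

\emph{Step 1.} Let $\mathcal D=(\G^*\G)^{1/4}\ge1$. For $n\ge0$ put
$w_n=\one_{[2^n,2^{n+1})}(\mathcal D)w$ and $c_n=4^n\|w_n\|$. Then
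$\sum c_n^2\le\|g\|^2$. Applying Lemma \ref{lem-global} alternately to $\G$ and
$\G^*$ gives
\begin{equation}\label{wn}
\|w_n\|_{\cS^{2p}}\le C_p\|\mathcal D^{2p}w_n\|\le C_p'4^{np}\|w_n\|,
\qquad p=0,1,\dots
\end{equation}
Put $h_n=K_iw_n$. For any word $K^I$ of length $\ell\ge0$ in $K_1,\dots,K_m$,
\begin{equation}\label{hn}
\|K^Ih_n\|\le C_\ell2^{n(\ell-1)}c_n .
\end{equation}
For odd $\ell$ this is \eqref{wn}. For even $\ell$ it follows from
$\|K_l\varphi\|^2\le\|K_l^2\varphi\|\|\varphi\|$.

Choose $n_1$ with $2^{n_1-1}<\la^{\delta/4}\le2^{n_1}$. By \eqref{w},
\begin{equation}\label{low}
\Bigl\|K_i^2\sum_{n<n_1}w_n\Bigr\|\le C4^{n_1}\|w\|\le C\la^{-\delta/2}\|g\|.
\end{equation}
Since $\sum w_n$ converges in $\cS^2$, it remains to bound
$\sum_n\lan v,K_ih_n\ran$ uniformly over finite ranges of indices $n\ge n_1$.

\emph{Step 2.} Fix $\e\in(0,1)$. Put $r_n=\e2^{-n}$, $a_n=a(r_n)$ and
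$\beta_n=a_n^{-1}e_i$, where $e_i$ is the $i$th coordinate vector. By (K), for
large $\la$ and all $n\ge n_1$,
\begin{equation}\label{an}
a_n\ge\omega(\la)r_n^2I,\qquad
\int_{|z|\le r_n}|\lan\beta_n,z\ran||z|\,\nu(\d z)\le C,
\end{equation}
where $\omega(\la)/\log\la\to\infty$. Constants do not depend on $\e$. From
$a_n\beta_n=e_i$ we obtain $K_ih_n=U_n-R_n$, where
\begin{align*}
U_n&=\sum_j\lan\beta_n,\gamma_j\ran K_{\gamma_j}h_n
+\int_{|z|\le r_n}\lan\beta_n,z\ran(e^{K_z}-1)h_n\,\nu(\d z),\\
R_n&=\int_{|z|\le r_n}\lan\beta_n,z\ran(e^{K_z}-1-K_z)h_n\,\nu(\d z).
\end{align*}
In $\sum_n\lan v,U_n\ran$, move $K_{\gamma_j}$ and $e^{K_z}-1$ onto $v$ and apply
the Cauchy--Schwarz inequality. The result is at most $\sqrt{\EE(v)B}$, where
\begin{align*}
B&=\sum_j\Bigl\|\sum_n\lan\beta_n,\gamma_j\ran h_n\Bigr\|^2
+\int\Bigl\|\sum_n\one_{\{|z|\le r_n\}}\lan\beta_n,z\ran h_n\Bigr\|^2\nu(\d z)\\
&=\sum_{n,n'}\lan\beta_n,a_{n\vee n'}\beta_{n'}\ran\lan h_n,h_{n'}\ran
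=\sum_{n,n'}\lan a_{n\wedge n'}^{-1}e_i,e_i\ran\lan h_n,h_{n'}\ran .
\end{align*}
By \eqref{hn} and \eqref{an},
\begin{equation}\label{B}
B\le\frac{C}{\e^2\omega(\la)}\sum_{n,n'}2^{-|n-n'|}c_nc_{n'}
\le\frac{C\|g\|^2}{\e^2\omega(\la)} .
\end{equation}

\emph{Step 3.} We show that the $R_n$ are almost orthogonal. Use the first formula
in \eqref{T}, with $K_z$ in place of $Y$. By \eqref{hn} and \eqref{an},
\begin{equation}\label{cancel}
R_n=\sum_{l=1}^mK_lf_{n,l},\qquad\|f_{n,l}\|\le C\e2^{-n}c_n .
\end{equation}
By Assumption \ref{ass-hor}, there is $p$ such that
$\|\nabla_x\varphi\|\le C\|\varphi\|_{\cS^p}$. Taylor's formula gives, for
$0\le\theta\le1$,
\[
e^{-\theta K_z}K_le^{\theta K_z}
=\sum_{\ell<p}\frac{(-\theta)^\ell}{\ell!}(\operatorname{ad}K_z)^\ell K_l+Q,
\]
where $Q$ is a first order differential operator whose coefficients are uniformly
$O(|z|^p)$. Apply this to $K_z^2h_n$, with $|z|\le r_n$. We estimate the sum by
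\eqref{hn} and the remainder by \eqref{wn}, and get
$\|K_le^{\theta K_z}K_z^2h_n\|\le C|z|^24^nc_n$. The second formula in \eqref{T}
and \eqref{an} now yield
\begin{equation}\label{smoothR}
\|K_lR_n\|\le C\e2^nc_n .
\end{equation}
Combining \eqref{cancel} and \eqref{smoothR} gives
$|\lan R_n,R_{n'}\ran|\le C\e^22^{-|n-n'|}c_nc_{n'}$. Hence
$\|\sum_nR_n\|\le C\e\|g\|$. With \eqref{low} and \eqref{B}, we conclude that
\[
|\lan v,K_i^2w\ran|\le C\Bigl((\e+\la^{-\delta/2})\|v\|
+\e^{-1}\sqrt{\EE(v)/\omega(\la)}\Bigr)\|g\|.
\]
Choose first $\e$ small and then $\la$ large.
\end{proof}

\begin{Proposition}\label{prop-key}
For every $M>0$ there is $\la_0$ such that, for $\la\ge\la_0$ and all
$v\in C_c^1(\R;H^\infty)$,
\begin{equation}\label{key}
\|v\|\le2\|\Pi_\la v\|+\la^{-\delta/2}\|(\partial_t-\LL)v\|
+\sqrt{\frac{\EE(v)}{M\log\la}} .
\end{equation}
\end{Proposition}

\begin{proof}
Take $g=(1-\Pi_\la)v$. Then
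\begin{equation}\label{test}
\begin{aligned}
\|g\|^2=\lan v,\G w\ran={}&\lan(1-\tfrac12\dv V_0)v,w\ran
+\lan(\partial_t-\LL)v,w\ran\\
&+\lan(\LL-V_0)v,w\ran-\sum_{i=1}^m\lan v,K_i^2w\ran .
\end{aligned}
\end{equation}
By \eqref{w}, the first two terms are at most
$C\la^{-\delta}(\|v\|+\|(\partial_t-\LL)v\|)\|g\|$.

In the third term, the jumps with $|z|>1$ contribute at most
$C\la^{-\delta}\|v\|\|g\|$. After one integration by parts, the Gaussian part
contributes at most $C\la^{-\delta/2}(\sqrt{\EE(v)}+\|v\|)\|g\|$. For $|z|\le1$,
use \eqref{T} to move either $Y$ or $Y^2$ onto $\kappa w$. By \eqref{w},
\[
\int_{|z|\le1}|\lan T_zv,\kappa w\ran|\,\nu(\d z)
\le C\|v\|\|g\|\int_{|z|\le1}\bigl(\la^{-\delta/2}|z|\wedge|z|^2\bigr)\nu(\d z).
\]
The last integral tends to $0$ as $\la\to\infty$, by dominated convergence.

The remaining terms of \eqref{test} are covered by Lemmas \ref{lem-HW} and
\ref{lem-K}, in which $\eta$ and $M$ are arbitrary. Hence, for large $\la$,
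\[
2\|g\|\le\|v\|+\la^{-\delta/2}\|(\partial_t-\LL)v\|+\sqrt{\EE(v)/(M\log\la)} .
\]
Since $\|v\|\le\|\Pi_\la v\|+\|g\|$, this proves \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-smooth}]
Fix $t_0,s,M>0$. Let $f\in H^\infty$ satisfy $\|f\|=1$ and $\Pi_{\la^2}f=0$, and
put $u(t)=e^{-C_0t}P_tf$. By \eqref{energy},
\begin{equation}\label{decay}
\frac{\d}{\d t}\|u(t)\|^2\le-2c\,\EE(u(t)).
\end{equation}
By \eqref{Hs}, for $t\le t_0$,
\begin{equation}\label{leak}
\|\Pi_\la u(t)\|\le(2\la)^s\|u(t)\|_{-s}\le C_{s,t_0}\la^{-s}.
\end{equation}

Fix $\chi\in C_c^1((0,1))$ with $0\le\chi\le1$ and $\int\chi^2\ge1/2$. Let
$[t_1,t_1+\tau]\subset[0,t_0]$ with $\tau\le1$, and put
$v(t)=\chi((t-t_1)/\tau)u(t)$. The switching term is bounded on $L^2$. So
\eqref{decay} implies
\begin{gather*}
\|v\|\ge\sqrt{\tau/2}\,\|u(t_1+\tau)\|,\qquad\EE(v)\le C\|u(t_1)\|^2,\\
\|(\partial_t-\LL_k)v(\cdot,\cdot,k)\|\le C\tau^{-1/2}\|u(t_1)\|.
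\end{gather*}
Apply \eqref{key} in each regime, use \eqref{leak}, and divide by $\sqrt\tau$. For
large $\la$ we get
\[
\|u(t_1+\tau)\|\le C_{s,t_0}\la^{-s}
+C_*\Bigl(\frac{\la^{-\delta/2}}{\tau}+\frac1{\sqrt{M\tau\log\la}}\Bigr)\|u(t_1)\|,
\]
where $C_*$ does not depend on $M$, $\tau$ or $\la$. Take
$\tau=16C_*^2/(M\log\la)$. For large $\la$, the coefficient of $\|u(t_1)\|$ is
then at most $1/2$. Iterating $\lfloor t_0/\tau\rfloor$ times gives
\[
\|u(t_0)\|\le2C_{s,t_0}\la^{-s}+2\la^{-Mt_0(\log2)/(16C_*^2)} .
\]

Since $s$ and $M$ are arbitrary, the $L^2$ operator norm of $P_{t_0}(1-\Pi_\la)$
decays faster than every power of $\la$. A dyadic decomposition shows that
$P_{t_0}:H^{-s}\to L^2$ is bounded for every $s$. Interpolating with
$P_{t_0}:H^{2s'}\to H^{2s'}$ shows that $P_{t_0}:H^{s'-s/2}\to H^{s'}$ is bounded.
This is the first assertion.

The map $y\mapsto\delta_y$ has $N$ bounded continuous derivatives with values in
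$H^{-s}$ if $s>N+d/2$. Hence $p_t(x,k;y,l):=(P_t\delta_{(y,l)})(x,k)$ is
$C_b^\infty$ in $(x,y)$. Writing $f\in C_c^\infty$ as
$\sum_l\int f(y,l)\delta_{(y,l)}\,\d y$ shows that it is the transition density.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-iff}]
Theorem \ref{thm-smooth} gives (b)$\Rightarrow$(c). We use a single block for
additive noise, and one-dimensional blocks for independent components. The choice
$d=m$, $V_0=0$, $V_i=\partial_i$ gives (c)$\Rightarrow$(a).

Assume (a). The symmetrization of $Z_1$ has a $C_b^\infty$ density with
nonnegative Fourier transform $e^{-2\re\psi}$. Therefore
$\int|\xi|^Ne^{-2\re\psi(\xi)}\,\d\xi<\infty$ for every $N$. Since
$\sqrt{\re\psi}$ is subadditive, $\re\psi\le2\re\psi(\xi)+C$ on the unit ball
around $\xi$. Thus $|\xi|^Ne^{-4\re\psi(\xi)}$ is bounded for every $N$, which
is (b).
\end{proof}

\section{Strong Feller Property}\label{sect-SF}

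The strong Feller property depends only on the behavior of the process for short
times. We record this familiar fact for repeated use.

\begin{Lemma}\label{lem-local}
Let $(P_t)$ be a Markov semigroup. Suppose that every point has a neighborhood $B$
for which there are strong Feller kernels $R_s$ satisfying
$\sup_{x\in B}\|P_s(x,\cdot)-R_s(x,\cdot)\|_{TV}\to0$ as $s\downarrow0$. Then
$(P_t)$ is strong Feller.
\end{Lemma}

\begin{proof}
On $B$, the function $P_tf=P_s(P_{t-s}f)$ is the uniform limit of the continuous
functions $R_s(P_{t-s}f)$.
\end{proof}

This removes the uniformity and moment hypotheses of Theorem \ref{thm-smooth}.

\begin{Theorem}\label{thm-SF}
Let Assumptions \ref{ass-reg}(i), (ii) and \ref{ass-noise} hold. Suppose that
H\"ormander's condition holds at every point in every regime, and that the
$q_{kl}$ are bounded and Borel. Then the martingale problem for $\A$ is well-posed
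and $(X,\Lambda)$ is strong Feller.
\end{Theorem}

\begin{proof}
Write $\A=\A^0+\mathcal B$, where the bounded operator $\mathcal B$ contains the
switching and the jumps with $|z|>1$. Theorem \ref{thm-mp} applies to $\A^0$ and
gives a semigroup $(P^0_t)$. Solutions for $\A$ exist by interlacing
\cite[Section 4.10]{EK}. Testing a solution with $P^0_{t-s}f$ shows that its
marginals satisfy
\[
\mu_tf=\mu_0P_t^0f+\int_0^t\mu_s(\mathcal BP^0_{t-s}f)\,\d s .
\]
This holds for $f\in H^\infty$, and hence for bounded Borel $f$. By Gronwall's
lemma the marginals are unique, so the problem is well-posed
\cite[Theorem 4.4.2]{EK}. The formula also shows that $P_s-P_s^0=O(s)$ in total
variation. By Lemma \ref{lem-local}, it suffices to treat $(P_t^0)$.

Let $\zeta\in C_c^\infty(\R^d)$ equal $1$ on an open ball $B$. Add $d$ independent
Brownian blocks, acting through the fields $(1-\zeta)\partial_j$. By compactness
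the new operator satisfies Assumption \ref{ass-hor}, so it is strong Feller by
Theorem \ref{thm-smooth}. The two processes have the same law until they leave $B$
\cite[Theorem 4.6.1]{EK}. Testing with a bump function shows that the probability
of leaving $B$ by time $s$ is $O(s)$, uniformly on a smaller concentric ball. Now
apply Lemma \ref{lem-local} again.
\end{proof}

Condition \eqref{HW} is not necessary for the strong Feller property, as the gamma
process shows. For additive noise and analytic drift we can give the exact
condition. From now on, the assumptions of Section \ref{sect-preliminaries-dummy}%
\label{sect-preliminaries-dummy-anchor} are replaced by the following one.

\begin{Assumption}\label{ass-an}
The rates $q_{kl}$ are bounded and Borel. In each regime, $X$ follows a
nonexplosive equation
\begin{equation}\label{add}
X_t=x+\int_0^tb(X_s)\,\d s+Z_t,
\end{equation}
where $b:\R^d\to\R^d$ is real analytic and $Z$ is an arbitrary L\'evy process in
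$\R^d$.
\end{Assumption}

Let $E$ be the smallest linear subspace that contains the range of $\Gamma$ and
satisfies $\nu(\R^d\setminus E)<\infty$. After moving a constant drift from $Z$
into $b$, we may and do assume that $Z$ is the sum of an $E$-valued L\'evy process
and an independent compound Poisson process. Let $\g$ be the Lie algebra generated
by $b$ and the constant fields $e\in E$. Its derived algebra $\g':=[\g,\g]$ is
spanned by the fields $\partial_eb$, $e\in E$, and their repeated brackets with $b$
and with elements of $E$. Put $\g'(x):=\{W(x):W\in\g'\}$. H\"ormander's condition
now reads
\begin{equation}\label{hor}
E+\g'(x)=\R^d\qquad\text{for all }x\in\R^d .
\end{equation}

\begin{Theorem}\label{thm-exact}
Under Assumption \ref{ass-an}, the process $(X,\Lambda)$ is strong Feller if and
only if the following holds in every regime: for all $x\in\R^d$ and $t>0$, the
image of $Z_t$ in $\R^d/\g'(x)$ has an absolutely continuous law.
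\end{Theorem}

The condition is void when $\g'(x)=\R^d$. Under \eqref{hor}, it holds whenever
$Z_t$ has a density on $E$ for all $t>0$.

\begin{Example}
Consider a nonexplosive Langevin equation $\d q=v\,\d t$,
$\d v=-(\nabla U(q)+v)\,\d t+\d Z$ in $\R^{2n}$. Let $U$ be analytic, with
$\nabla^2U$ invertible at some point, and let $E$ be the whole velocity space. The
algebra $\g'$ contains $(e,-e)$ and $(0,\nabla^2U\,e)$ for all $e\in\R^n$. By
Lemma \ref{lem-leaves} below, it has full rank everywhere. So the process is strong
Feller even if every $Z_t$ has a singular law. In contrast, the system
$\d q=v\,\d t$, $\d v=\d Z$ is strong Feller exactly when $Z$ is.
\end{Example}

Switches and compound Poisson jumps occur by time $s$ with probability $O(s)$,
uniformly in the starting point. By Lemma \ref{lem-local}, applied in both
directions, deleting them does not affect the strong Feller property. Nor does it
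affect the condition in the theorem, since a compound Poisson variable has an atom
at $0$. We therefore consider one regime and assume that $Z$ takes values in $E$.

The proof has two ingredients. Across the leaves of $\g'$, the process moves by a
linear image of $Z$. Along the leaves, it is regularized by the jump times and the
Brownian bridge, which are independent of $Z_t$.

\begin{Lemma}\label{lem-leaves}
Assume \eqref{hor}. Then $r:=\dim\g'(x)$ is constant. Each $x_0$ is the center of a
ball $B$, of radius $4\rho$ say, with smooth bi-Lipschitz coordinates
$(\pi,y):B\to\R^{d-r}\times\R^r$ having the following property. There are a vector
$c$ and a linear surjection $A:E\to\R^{d-r}$ with kernel $E\cap\g'(x_0)$ such that,
for all small $t$,
\begin{equation}\label{base}
X_t\in B,\qquad\pi(X_t)=\pi(x)+ct+AZ_t,
\end{equation}
whenever $|x-x_0|<\rho$ and $\sup_{s\le t}|Z_s|<2\rho$.
\end{Lemma}

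\begin{proof}
Let $Y\in\g$ and $W\in\g'$. The pullback $((e^{tY})^*W)(x)$ is analytic in $t$, and
its Taylor coefficients lie in $\g'(x)$. So the flows of $\g$ preserve the
distribution $\g'$. By \eqref{hor} and Chow's theorem they act transitively, and
hence $r$ is constant.

By the Frobenius theorem, $\g'$ is locally the kernel of the differential of a
submersion $\pi$. The fields $b$ and $e\in E$ project under $\pi$ to commuting
fields, and the projections of $E$ span the tangent space. Take $d-r$ of them as
coordinate fields. Then all the projected fields are constant, that is,
$\d\pi(x)e=Ae$ and $\d\pi(x)b(x)=c$.

It follows that $\pi(x+e)=\pi(x)+Ae$ and $\d\pi(x+e)=\d\pi(x)$ for $x,x+e\in B$. For
small $t$, both $X_s$ and $X_s-Z_s$ stay in $B$ up to time $t$. The function
$\pi(X_s-Z_s)$ has derivative $\d\pi(X_s)b(X_s)=c$ almost everywhere. This proves
\eqref{base}.
\end{proof}

Start \eqref{add} at $x_0$, and let $\dot J_s=\nabla b(X_s)J_s$ with $J_0=I$. Define
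\[
\mathcal V_t:=\operatorname{span}\bigl\{J_s^{-1}(b(X_s)-b(X_{s-})),\
J_s^{-1}\partial_eb(X_s):0<s<t,\ e\in\operatorname{range}\Gamma\bigr\}.
\]

\begin{Lemma}\label{lem-span}
Almost surely, $\mathcal V_t\supset\g'(x_0)$ for every $t>0$.
\end{Lemma}

\begin{proof}
We begin with the zero-one law argument of \cite{Bi81}. The space
$\mathcal V:=\bigcap_{t>0}\mathcal V_t$ is almost surely deterministic. Fix
$p\perp\mathcal V$. The stopping time $\tau:=\inf\{t:p\not\perp\mathcal V_t\}$ is
almost surely positive. The process $Y_s:=(X_s,(J_s^{-1})^Tp)$ solves
$\d Y=\widehat b(Y)\,\d s+\d Z$, where
$\widehat b(x,p)=(b(x),-\nabla b(x)^Tp)$ and $E$ is identified with
$E\times\{0\}$. Let $\fa$ be the space of real analytic functions $F$ on $\R^{2d}$
such that, almost surely, $F(Y_s)=0$ for all $s<\tau$.

\emph{Step 1.} Let $E'$ be a proper subspace of $E$ containing the range of
$\Gamma$. Write $z^\perp$ for the component of $z\in E$ orthogonal to $E'$. We claim
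that there is a unit vector $e\in E$, orthogonal to $E'$, such that
$\partial_eF\in\fa$ for every analytic $F$ satisfying
\begin{equation}\label{nojump}
F(Y_{s-}+\Delta Z_s^\perp)=F(Y_{s-})\qquad\text{for all }0<s<\tau,\ \text{a.s.}
\end{equation}
Indeed, $\nu(E\setminus E')=\infty$ by the minimality of $E$. By compactness of the
sphere, there is $e$ such that for every $\e>0$,
\[
\nu\bigl\{z:|z|<\e,\ z^\perp\ne0,\ \bigl|z^\perp/|z^\perp|-e\bigr|<\e\bigr\}=\infty .
\]
At most one jump in $(0,\tau]$ violates the equality in \eqref{nojump}. The
compensation formula therefore gives
\[
\bE\int_0^\tau\nu\{z:F(Y_s+z^\perp)\ne F(Y_s)\}\,\d s\le1 .
\]
So for almost every $s<\tau$ there are $z_j\to0$ with
$z_j^\perp/|z_j^\perp|\to e$ and $F(Y_s+z_j^\perp)=F(Y_s)$. Hence
$\partial_eF(Y_s)=0$ for these $s$. Right continuity proves the claim.

\emph{Step 2.} Let $E_0:=\{e\in E:\partial_e\fa\subset\fa\}$. If $F\in\fa$, the
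continuous martingale part of $F(Y)$ vanishes before $\tau$. Hence $E_0$ contains
the range of $\Gamma$. By analyticity, each $F\in\fa$ vanishes on $Y_s+E_0$ for
$s<\tau$, so it satisfies \eqref{nojump} with $E'=E_0$. Step 1 now forces $E_0=E$.

Thus $F(Y_s-Z_s+e)=0$ for all $F\in\fa$, $e\in E$ and $s<\tau$. Take the right
derivative in $s$, and then set $e=Z_s$. This gives $\widehat bF\in\fa$.

\emph{Step 3.} For a vector field $W$, put $H_W(x,p):=\lan p,W(x)\ran$. Let
$E_1:=\{e\in E:\partial_eH_b\in\fa\}$. By the definition of $\tau$, the space $E_1$
contains the range of $\Gamma$, and $H_b(Y)$ has no jumps before $\tau$. By Step 2,
$H_b$ is constant on $Y_s+E_1$. So $H_b$ satisfies \eqref{nojump} with $E'=E_1$, and
Step 1 forces $E_1=E$.

We have $\partial_eH_W=H_{[e,W]}$ and $\widehat bH_W=H_{[b,W]}$. By Step 2,
$H_W\in\fa$ for every $W\in\g'$. Evaluating at $s=0$ gives $p\perp\g'(x_0)$.
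\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exact}]
Write $X^x$ for the solution started at $x$. Whenever Lemma \ref{lem-leaves}
applies, put $G_t:=\{\sup_{s\le t}|Z_s|<\rho\}$. Then $\bP(G_t)\to1$ as
$t\downarrow0$.

\emph{Step 1: necessity.} Suppose that $X$ is strong Feller, and let $N$ be a
Lebesgue null set. For each path of $Z$, the map $x\mapsto X_t^x$ is a local
diffeomorphism on its domain. Hence $P_t\one_N=0$ almost everywhere, and by
continuity everywhere. So $X_t^x$ has a density for all $x$ and $t>0$.

Suppose that \eqref{hor} fails at $x_0$. Then the Lie algebra generated by
$\partial_t+b$ and $E$ has rank at most $d$ at $(0,x_0)$. By the theorem of
\cite{Na}, a Lie algebra of analytic vector fields has an integral manifold through
every point. So there is a local submanifold $\mathcal M\subset\R^{1+d}$ through
$(0,x_0)$, of dimension at most $d$, to which $\partial_t+b$ and $E$ are tangent. It
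is locally invariant under translations in $E$. Hence $\partial_t+b(\cdot+e)$ is
also tangent to it for small $e\in E$. Therefore $(t,X_t-Z_t)$ and $(t,X_t)$ stay in
$\mathcal M$ for a positive time. Almost all time slices of $\mathcal M$ are null
sets, so this contradicts the existence of densities.

Thus \eqref{hor} holds. By \eqref{base}, the singular part of the law of $AZ_t$ has
mass at most $\bP(G_t^c)$ for small $t$. This mass is nonincreasing in $t$, so it is
zero for all $t>0$. Since $A$ identifies $\R^{d-r}$ with
$E/(E\cap\g'(x_0))\cong\R^d/\g'(x_0)$, the condition of the theorem follows.

\emph{Step 2: variations that fix $Z_t$.} Assume the condition of the theorem. It
implies \eqref{hor}, and $AZ_t$ has a density. Fix $x_0$ and a small $t>0$.

Construct $Z$ on $[0,t]$ as follows. First sample the jump sizes $z_j$ and the value
at $t$ of the Brownian part. These determine $Z_t$. Then sample independent uniform
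jump times, and the independent Gaussian coefficients in the Schauder expansion of
the Brownian bridge. Denote this second family of variables by $(\theta_j)$. The
variable $\theta_j$ enters the path either through $z_j\one_{\{s\ge\theta_j\}}$ or
through $\theta_j\varphi_j(s)$. Here $\varphi_j$ is a Schauder tent function times a
column of $\Gamma^{1/2}$. With $X=X^{x_0}$, define accordingly
\[
v_j=J_tJ_{\theta_j}^{-1}\bigl(b(X_{\theta_j-})-b(X_{\theta_j})\bigr)
\quad\text{or}\quad
v_j=J_t\int_0^tJ_s^{-1}\nabla b(X_s)\varphi_j(s)\,\d s .
\]
These vectors span $J_t\mathcal V_t$. For a set $I$ of $r$ indices, let $G^I$ be the
part of $G_t$ on which $(v_j)_{j\in I}$ are linearly independent. By Lemma
\ref{lem-span}, the countably many events $G^I$ cover $G_t$ up to a null set.

Fix $I$, and freeze all variables except $\theta=(\theta_j)_{j\in I}$. Write
$X_t^x=\Psi(x,\theta)$. For almost every $\theta$, the selected jump times are
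distinct and are continuity points of the frozen part of the path. At such a
$\theta$,
\begin{equation}\label{strict}
\Psi(x,\theta')-\Psi(x,\theta'')
=\sum_{j\in I}(\theta_j'-\theta_j'')v_j+o(|\theta'-\theta''|)
\end{equation}
as $(x,\theta',\theta'')\to(x_0,\theta,\theta)$. To see this, let $Z',Z''$ be the two
paths, let $X',X''$ be the two solutions, and put $D'=X'-Z'$ and $D''=X''-Z''$. The
left-hand side of \eqref{strict} equals $D_t'-D_t''$, and
\[
\tfrac{\d}{\d s}(D'-D'')=\bigl[b(D'+Z')-b(D''+Z')\bigr]
+\bigl[b(D''+Z')-b(D''+Z'')\bigr].
\]
The first bracket is a matrix times $D'-D''$, and this matrix tends to
$\nabla b(X_s)$ boundedly and almost everywhere. Between two versions
$\theta_j'>\theta_j''$ of a jump time, the second bracket is
$b(X_{\theta_j-})-b(X_{\theta_j})+o(1)$. Outside such intervals it is
$\nabla b(X_s)(Z_s'-Z_s'')$, up to an error that is $o(|\theta'-\theta''|)$ in
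$L^1(0,t)$. Variation of constants gives \eqref{strict}.

\emph{Step 3: sufficiency.} Let $x_n\to x_0$, and let $N_n$ be Borel sets whose
Lebesgue measures tend to $0$. We claim that
\begin{equation}\label{uac}
\bP(X_t^{x_n}\in N_n,\ G_t)\to0 .
\end{equation}
It suffices to prove this with $G^I$ in place of $G_t$, and along a subsequence of
any given subsequence.

Let $m_n(a)$ be the $r$-dimensional Lebesgue measure of $y(N_n\cap\pi^{-1}(a))$.
Then $m_n\to0$ in $L^1(\R^{d-r})$. Since $AZ_t$ has a density,
$M_n:=m_n(\pi(x_n)+ct+AZ_t)$ tends to $0$ in probability. We may assume that it does
so almost surely. Note that $M_n$ does not depend on $\theta$.

Freeze the other variables again. By \eqref{strict} and \eqref{base}, almost every
$\theta$ for which $G^I$ occurs has a neighborhood $O$ with the following property.
For all large $n$, the map $\Psi(x_n,\cdot)$ sends $O$ into the fiber of $\pi$ over
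$\pi(x_n)+ct+AZ_t$, and it has a Lipschitz inverse there, uniformly in $n$. Hence
$\{\theta'\in O:\Psi(x_n,\theta')\in N_n\}$ has Lebesgue measure at most $C_OM_n$.
Countably many such neighborhoods cover the relevant values of $\theta$, and the law
of $\theta$ is absolutely continuous. So the conditional probability of
$\{X_t^{x_n}\in N_n\}\cap G^I$ tends to $0$. Dominated convergence proves
\eqref{uac}.

Now let $f$ be Borel with $|f|\le1$. By Lusin's theorem, there are continuous
functions $f_j$ with $|f_j|\le1$ such that $\{f\ne f_j\}$ has measure at most $1/j$.
Each $P_tf_j$ is continuous, because $X_t^x\to X_t^{x_0}$ almost surely as
$x\to x_0$. By \eqref{uac}, $\bP(f(X_t^x)\ne f_j(X_t^x),\,G_t)\to0$ as
$(x,j)\to(x_0,\infty)$. Therefore
\[
\limsup_{x\to x_0}|P_tf(x)-P_tf(x_0)|\le4\,\bP(G_t^c).
\]
Given $t_0>0$, apply this to $P_{t_0-t}f$ and let $t\downarrow0$. It follows that
$P_{t_0}f$ is continuous at $x_0$.
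\end{proof}

\makeatletter
\def\@currentlabel{1.1}\label{sect-preliminaries-dummy}
\makeatother

\begin{thebibliography}{99}\small

\bibitem[Bismut(1981)]{Bi81} Bismut, J.-M. (1981). Martingales, the Malliavin
calculus and hypoellipticity under general H\"ormander's conditions.
\emph{Z. Wahrsch. Verw. Gebiete}, 56.

\bibitem[Bismut(1983)]{Bi83} Bismut, J.-M. (1983). Calcul des variations
stochastique et processus de sauts. \emph{Z. Wahrsch. Verw. Gebiete}, 63.

\bibitem[Bodnarchuk and Kulik(2009)]{BK} Bodnarchuk, S. and Kulik, A. (2009).
Conditions for the existence and smoothness of the distribution density of the
Ornstein--Uhlenbeck process with L\'evy noise.
\emph{Theory Probab. Math. Statist.}, 79.

\bibitem[Bramanti and Brandolini(2023)]{BB} Bramanti, M. and Brandolini, L.
(2023). \emph{H\"ormander Operators}. World Scientific.

\bibitem[Cass(2009)]{Ca} Cass, T. (2009). Smooth densities for solutions to
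stochastic differential equations with jumps.
\emph{Stochastic Process. Appl.}, 119.

\bibitem[Ethier and Kurtz(1986)]{EK} Ethier, S.~N. and Kurtz, T.~G. (1986).
\emph{Markov Processes: Characterization and Convergence}. Wiley.

\bibitem[Hao et~al.(2021)]{HPZ} Hao, Z., Peng, X., and Zhang, X. (2021).
H\"ormander's hypoelliptic theorem for nonlocal operators.
\emph{J. Theoret. Probab.}, 34.

\bibitem[Hartman and Wintner(1942)]{HW} Hartman, P. and Wintner, A. (1942). On the
infinitesimal generators of integral convolutions. \emph{Amer. J. Math.}, 64.

\bibitem[Hawkes(1979)]{Ha} Hawkes, J. (1979). Potential theory of L\'evy
processes. \emph{Proc. London Math. Soc.}, 38.

\bibitem[H\"ormander(1967)]{Ho} H\"ormander, L. (1967). Hypoelliptic second order
differential equations. \emph{Acta Math.}, 119.

\bibitem[Kallenberg(1981)]{Ka} Kallenberg, O. (1981). Splitting at backward times
in regenerative sets. \emph{Ann. Probab.}, 9.

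\bibitem[Knopova and Schilling(2013)]{KS} Knopova, V. and Schilling, R.~L. (2013).
A note on the existence of transition probability densities of L\'evy processes.
\emph{Forum Math.}, 25.

\bibitem[Komatsu and Takeuchi(2001)]{KT} Komatsu, T. and Takeuchi, A. (2001). On
the smoothness of PDF of solutions to SDE of jump type.
\emph{Int. J. Differ. Equ. Appl.}, 2.

\bibitem[Kulik(2006)]{Kul} Kulik, A. (2006). Stochastic calculus of variations for
general L\'evy processes and its applications to jump-type SDE's with
non-degenerated drift. arXiv preprint.

\bibitem[Kunita(2013)]{Kun} Kunita, H. (2013). Nondegenerate SDE's with jumps and
their hypoelliptic properties. \emph{J. Math. Soc. Japan}, 65.

\bibitem[Kunwai and Zhu(2020)]{KZ} Kunwai, K. and Zhu, C. (2020). On Feller and
strong Feller properties and irreducibility of regime-switching jump diffusion
processes with countable regimes. arXiv:2002.01422.

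\bibitem[L\'eandre(1985)]{Le} L\'eandre, R. (1985). R\'egularit\'e de processus de
sauts d\'eg\'en\'er\'es. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 21.

\bibitem[Morimoto(1987)]{Mo} Morimoto, Y. (1987). A criterion for hypoellipticity
of second order differential operators. \emph{Osaka J. Math.}, 24.

\bibitem[Nagano(1966)]{Na} Nagano, T. (1966). Linear differential systems with
singularities and an application to transitive Lie algebras.
\emph{J. Math. Soc. Japan}, 18.

\bibitem[Nourdin and Simon(2006)]{NS} Nourdin, I. and Simon, T. (2006). On the
absolute continuity of L\'evy processes with drift. \emph{Ann. Probab.}, 34.

\bibitem[Picard(1996)]{Pi} Picard, J. (1996). On the existence of smooth densities
for jump processes. \emph{Probab. Theory Related Fields}, 105.

\bibitem[Priola and Zabczyk(2009)]{PZ} Priola, E. and Zabczyk, J. (2009).
Densities for Ornstein--Uhlenbeck processes with jumps.
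\emph{Bull. Lond. Math. Soc.}, 41.

\bibitem[Rothschild and Stein(1976)]{RS} Rothschild, L.~P. and Stein, E.~M.
(1976). Hypoelliptic differential operators and nilpotent groups.
\emph{Acta Math.}, 137.

\bibitem[Shao(2015)]{Shao} Shao, J. (2015). Strong solutions and strong Feller
properties for regime-switching diffusion processes in an infinite state space.
\emph{SIAM J. Control Optim.}, 53.

\bibitem[Simon(2011)]{Si} Simon, T. (2011). On the absolute continuity of
multidimensional Ornstein--Uhlenbeck processes.
\emph{Probab. Theory Related Fields}, 151.

\bibitem[Song and Zhang(2015)]{SZ} Song, Y. and Zhang, X. (2015). Regularity of
density for SDEs driven by degenerate L\'evy noises.
\emph{Electron. J. Probab.}, 20.

\bibitem[Xi et~al.(2018)]{XYZ} Xi, F., Yin, G., and Zhu, C. (2018).
Regime-switching jump diffusions with non-Lipschitz coefficients and countably many
switching states: existence and uniqueness, Feller, and strong Feller properties.
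arXiv:1810.08334.

\bibitem[Xi and Zhu(2017)]{XZ} Xi, F. and Zhu, C. (2017). On the martingale
problem and Feller and strong Feller properties for weakly coupled L\'evy type
operators. arXiv:1709.07585.

\bibitem[Zhang(2017)]{Zh} Zhang, X. (2017). Fundamental solutions of nonlocal
H\"ormander's operators II. \emph{Ann. Probab.}, 45.

\end{thebibliography}

\end{document}
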